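# A ZFC proof of $\omega_1^2\nrightarrow(\omega_1^2,3)^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that $\kappa^2\nrightarrow(\kappa^2,3)^2$ for every infinite successor cardinal $\kappa$. For $\kappa=\omega_1$ this settles a problem of Erdős and Hajnal and answers a question of Baumgartner. We deduce lower bounds for the ordinal Ramsey numbers of finite powers of $\kappa$. These bounds are exact for triangles. Under PFA they are exact for all finite cliques when $\kappa=\omega_1$.

## 1. Introduction

The relation $\rho\to(\sigma,m)^2$ says that every graph on the ordinal $\rho$ has an independent set of order type $\sigma$ or a clique with $m$ vertices. We write $r(\sigma,m)$ for the least such $\rho$. Products and powers are ordinal operations, except in $2^\mu$ and $2^{\aleph_0}$.

Specker [13] proved that $\omega^2\to(\omega^2,m)^2$ for all finite $m$. Whether the analogous relation

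$$\omega_1^2\to(\omega_1^2,3)^2 \tag{1}$$

can hold is a problem of Erdős and Hajnal dating from the 1970s [4, 5]. They asked whether (1) follows from $\mathrm{MA}_{\aleph_1}+2^{\aleph_0}=\aleph_2$. Baumgartner asked whether it follows from the Proper Forcing Axiom (PFA). See Golshani [9] for these questions and their status in August 2026.

### Previous results

All earlier refutations of (1) use hypotheses beyond ZFC.

- Hajnal [10] refuted (1) from CH. More generally, $2^\mu=\mu^+$ implies $(\mu^+)^2\nrightarrow((\mu^+)^2,3)^2$. This is due to Hajnal for regular $\mu$ and to Baumgartner [1] for singular $\mu$.
- Baumgartner [1] obtained the negative relation from a Suslin tree, and Takahashi [14] refuted (1) from the stick principle.
- Larson [11] obtained it at $\mu^+$, for regular $\mu$, from $\mathfrak d_\mu=\mu^+$.
- Golshani [9] showed that the failure of (1) is consistent with $\mathrm{MA}_{\aleph_1}(\sigma\text{-centered})+2^{\aleph_0}=\aleph_2$.

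In the positive direction, Baumgartner [2] proved that $\mathrm{MA}_{\aleph_1}$ implies $\omega_1\omega\to(\omega_1\omega,m)^2$ for all finite $m$.

For higher powers, Erdős, Hajnal and Larson [6] proved that for every infinite regular $\kappa$ and all positive integers $k,\ell$,

$$\kappa^{k\ell+1}\to(\kappa^{k+1},\ell+1)^2. \tag{2}$$

They showed that (2) is sharp when $\kappa=\mu^+=2^\mu$. In ZFC they proved $\kappa^{k\ell}\nrightarrow(\kappa^{k+1},2^{\ell-1}+1)^2$ for $k\ge4$.

### New results

**Theorem A (ZFC).** *For every infinite successor cardinal $\kappa$,*
$$\kappa^2\nrightarrow(\kappa^2,3)^2 .$$

Thus (1) is refutable in ZFC, and both questions above have negative answers. The theorem includes successors of singular cardinals.

**Theorem B (ZFC).** *Let $\kappa$ be an infinite successor cardinal, and let $k\ge1$ and $m\ge2$ be integers. Then*
$$r(\kappa^{k+1},m)\ge\kappa^{k\lceil\log_2m\rceil+1}.$$
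*Moreover, $r(\kappa^{k+1},3)=\kappa^{2k+1}$.*

This removes the restriction $k\ge4$ from the ZFC bound of [6] at successor cardinals. For example, $r(\omega_1^2,3)=\omega_1^3$.

**Theorem C (PFA).** *For all integers $k\ge1$ and $m\ge2$,*
$$r(\omega_1^{k+1},m)=\omega_1^{k\lceil\log_2m\rceil+1}.$$

So, if PFA is consistent, the bound in Theorem B cannot be improved in ZFC for any $k$ or $m$. In particular, $\omega_1^3\to(\omega_1^2,4)^2$ holds under PFA, while it fails under CH by [6].

### The method

The proof of Theorem A loosely resembles the stabilization argument of Garti and Shelah [8]. They attach to each ordinal below $\mu^+$ a sequence of data from smaller cardinals. They then use regularity to freeze the relevant data, including the threshold from which the sequence behaves as desired. Since they must control whole tails of sequences, they assume that certain products are highly directed.

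Our aim is to find an edge in every large set, rather than to find a homogeneous set. The position of an ordinal $\xi$ inside an ordinal $\alpha<\mu^+$ is coded by an $\omega$-sequence of ordinals below a fixed $\theta<\mu^+$. We freeze a threshold and only the finitely many coordinates up to it. A sign condition at the threshold, (E2) below, makes the uncontrolled tails harmless. As a result we need no directedness hypothesis and no theorem of [8].

The coding comes from the Milner–Rado paradox [12]. The interlacing of two vertices is in the spirit of Specker's proof of $\omega^3\nrightarrow(\omega^3,3)^2$ [13]. Theorem C combines the clique-doubling idea of Erdős and Milner [7] with Todorcevic's method of models as side conditions [15].

## 2. Preliminaries

Cartesian products of ordinals are ordered lexicographically, so $\tau\times\sigma$ has order type $\sigma\cdot\tau$. The *columns* of $X\subseteq\tau\times\sigma$ are the sets $X_a=\{\alpha:(a,\alpha)\in X\}$. The following two lemmas are classical.

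**Lemma 1.** *Let $\kappa$ be an infinite regular cardinal and let $1\le n<\omega$.*

(a) *In a well-ordered set, a union of fewer than $\kappa$ sets of type $<\kappa^n$ has type $<\kappa^n$.*

(b) *A set $X\subseteq\kappa\times\kappa$ has type $\kappa^2$ if and only if it has $\kappa$ columns of size $\kappa$.*

(c) *If $\tau<\kappa^n$ and every column of $X\subseteq\tau\times\sigma$ has size $<\kappa$, then $X$ has type $<\kappa^n$.*

*Proof.* For (a), it suffices to show that $\kappa^n$ itself is not such a union. For $n=1$ this is regularity.

Assume (a) for $n$, and split $\kappa^{n+1}$ into $\kappa$ consecutive blocks of type $\kappa^n$. A set that meets $\kappa$ blocks in type $\kappa^n$ has type $\kappa^{n+1}$. Any other set consists of a bounded part followed by a part whose proper initial segments have type $<\kappa^n$. Such a set has type $<\kappa^{n+1}$. This characterization, together with (a) for $n$, gives (a) for $n+1$. For $n=1$ it is statement (b).

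For (c), write $\tau=\kappa\cdot\eta+\eta'$ with $\eta'<\kappa$. A sum of length $\kappa$ of ordinals below $\kappa$ is at most $\kappa$. Hence $\operatorname{otp}X\le\kappa\cdot\eta+\eta''$ for some $\eta''<\kappa$. Both summands are below $\kappa^n$, so their sum is too. ∎

**Lemma 2 (Milner–Rado).** *Let $\mu$ be an infinite cardinal. Every $\alpha<\mu^+$ is the union of sets $A^\alpha_0\subseteq A^\alpha_1\subseteq\cdots$ with $\operatorname{otp}A^\alpha_n\le\mu^n$ for all $n<\omega$.*

*Proof.* Use induction on $\alpha$. If $\alpha\le1$, put $A^\alpha_n=\alpha$.

Otherwise split $\alpha$ into consecutive intervals $I_\eta$ $(\eta<\nu)$ of type $<\alpha$, with $\nu\le\mu$. We can take $\nu=2$ if $\alpha$ is a successor and $\nu=\operatorname{cf}\alpha$ if $\alpha$ is a limit. Decompose each interval by the induction hypothesis. Put $A^\alpha_0=\emptyset$, and let $A^\alpha_{n+1}$ be the union of the $n$-th sets of all the intervals. Its type is at most $\mu^n\cdot\mu$. ∎

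## 3. Proof of Theorem A

Let $\kappa=\mu^+$. Let $\theta=\sup_{n<\omega}\mu^n$, a limit ordinal below $\kappa$. Fix sets $A^\alpha_n$ as in Lemma 2. For $\alpha,\xi<\kappa$, define $p_\alpha(\xi)\in{}^\omega\theta$ by

$$p_\alpha(\xi)(n)=\operatorname{otp}(A^\alpha_n\cap\xi).$$

Between sequences, $\le$ always denotes the coordinatewise order. If $\xi\le\eta$, then

$$p_\alpha(\xi)\le p_\alpha(\eta), \tag{3}$$

and for each $n$,

$$p_\alpha(\xi)(n)<p_\alpha(\eta)(n)\iff A^\alpha_n\cap[\xi,\eta)\ne\emptyset. \tag{4}$$

### 3.1. The graph

The graph $G_\kappa$ has vertex set $\kappa\times\kappa$. Join $(a,\alpha)$ and $(b,\beta)$ if

$$a<b<\alpha<\beta$$

and there is $n<\omega$ such that:

- **(E1)** $p_\alpha(b)\restriction n=p_\beta(\alpha)\restriction n$;
- **(E2)** $p_\alpha(b)(n)<p_\beta(\alpha)(n)$;
- **(E3)** $p_\alpha(\xi)\restriction n\ne p_\beta(\xi)\restriction n$ for every $\xi$ with $b<\xi<\alpha$.

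There are no other edges. By (E1) and (E2), the integer $n$ is unique. We call it the *level* of the edge.

**Lemma 3.** *$G_\kappa$ has no triangle.*

*Proof.* Suppose that $u=(a,\alpha)$, $v=(b,\beta)$ and $w=(c,\gamma)$ form a triangle, with $a<b<c$. The order conditions on the three edges give

$$a<b<c<\alpha<\beta<\gamma .$$

Let $n$ be the smaller of the levels of $uv$ and $vw$. Write $q_\zeta(\xi)=p_\zeta(\xi)\restriction n$. Then

$$q_\gamma(\alpha)\le q_\gamma(\beta)=q_\beta(c)\le q_\beta(\alpha)=q_\alpha(b)\le q_\alpha(c). \tag{5}$$

The three inequalities are instances of (3). The first equality follows from (E1) for $vw$, and the second from (E1) for $uv$.

Let $\ell$ be the level of $uw$. By (E2) for $uw$, we have $p_\alpha(c)(\ell)<p_\gamma(\alpha)(\ell)$. Comparing this with (5) shows that $\ell\ge n$. Now (E1) for $uw$ gives $q_\alpha(c)=q_\gamma(\alpha)$. Hence all six terms of (5) are equal.

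If $uv$ has level $n$, then $q_\alpha(c)=q_\beta(c)$ contradicts (E3) for $uv$, because $b<c<\alpha$.

If $vw$ has level $n$, then $q_\beta(\alpha)=q_\gamma(\alpha)$ contradicts (E3) for $vw$, because $c<\alpha<\beta$. ∎

For the rest of this section, fix $X\subseteq\kappa\times\kappa$ of order type $\kappa^2$. We shall find an edge inside $X$.

### 3.2. Freezing finitely many coordinates

Write $\exists^*$ for "for unboundedly many ordinals below $\kappa$". Write $\forall^*$ for "for all sufficiently large ordinals below $\kappa$". Both quantifiers are first-order expressible in the structure

$$\mathfrak A=(\kappa;<,X,(P_n)_{n<\omega}),\qquad\text{where }P_n(\alpha,\xi)=p_\alpha(\xi)(n).$$

Let $E$ be the set of ordinals $\delta\in(\theta,\kappa)$ that are universes of elementary substructures of $\mathfrak A$. The language is countable and $\kappa$ is regular and uncountable. So $E$ is unbounded in $\kappa$, and it consists of limit ordinals.

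Suppose that $\delta\in E$ and that $S\subseteq\kappa$ is definable in $\mathfrak A$ from parameters below $\delta$. Then:

- **(R1)** If $S$ has an element $\ge\delta$, then $S$ is unbounded in $\kappa$.
- **(R2)** If $[\xi_0,\delta)\subseteq S$ for some $\xi_0<\delta$, then $[\xi_0,\kappa)\subseteq S$.

Indeed, by elementarity a bound for $S$ in (R1), or a counterexample in (R2), could be found below $\delta$.

For $L<\omega$ and $s,t\in{}^L\theta$, let $\psi_{s,t}(a,\xi,\eta,\alpha)$ be the formula

$$(a,\alpha)\in X\ \wedge\ p_\alpha(\xi)\restriction L=s\ \wedge\ p_\alpha(\eta)\restriction L=t .$$

Its parameters are finitely many ordinals below $\theta$. Let $\Phi(s,t)$ be the statement

$$\exists^*a\ \forall^*\xi\ \forall^*\eta\ \exists^*\alpha\ \ \psi_{s,t}(a,\xi,\eta,\alpha).$$

**Lemma 4.** *Let $(e,\varepsilon)\in X$ and $\delta,\delta'\in E$, with $\min E\le e<\delta<\delta'\le\varepsilon$. Suppose that $p_\varepsilon(\xi)\restriction L=s$ for all sufficiently large $\xi<\delta$, and that $p_\varepsilon(\eta)\restriction L=t$ for all sufficiently large $\eta<\delta'$. Then $\Phi(s,t)$ holds.*

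*Proof.* Choose $\xi_0<\delta$ and $\eta_0<\delta'$ such that $\psi_{s,t}(e,\xi,\eta,\varepsilon)$ holds for all $\xi\in[\xi_0,\delta)$ and $\eta\in[\eta_0,\delta')$. For such $\xi$ and $\eta$, (R1) at $\delta'$ gives

$$\exists^*\alpha\ \psi_{s,t}(e,\xi,\eta,\alpha).$$

For each $\xi\in[\xi_0,\delta)$, (R2) at $\delta'$ then gives

$$\forall^*\eta\ \exists^*\alpha\ \psi_{s,t}(e,\xi,\eta,\alpha).$$

As a property of $\xi$, this has all its parameters below $\delta$. So (R2) at $\delta$ gives

$$\forall^*\xi\ \forall^*\eta\ \exists^*\alpha\ \psi_{s,t}(e,\xi,\eta,\alpha).$$

As a property of $e$, this has all its parameters below $\theta$. So (R1) at $\min E$ gives $\Phi(s,t)$. ∎

**Lemma 5.** *There are $n<L<\omega$ and $s_1\le s_2\le s_3\le s_4$ in ${}^L\theta$ such that $\Phi(s_1,s_3)$ and $\Phi(s_2,s_4)$ hold, and*

$$s_1\restriction n\ne s_2\restriction n=s_3\restriction n\ne s_4\restriction n,\qquad s_2(n)<s_3(n). \tag{6}$$

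*Proof.* By Lemma 1(b), choose $e\ge\min E$ such that $X_e$ is unbounded in $\kappa$. Choose an increasing sequence $\langle x_\iota:\iota\le\theta+1\rangle$ in $(e,\kappa)$ such that $E\cap(x_\iota,x_{\iota+1})$ has type at least $\theta$ for every $\iota\le\theta$. Then choose $\varepsilon\in X_e$ above $x_{\theta+1}$. Write $A_i=A^\varepsilon_i$.

We use the following observation twice. Since $\operatorname{otp}A_i<\theta$, the set $A_i$ cannot meet every member of an increasing $\theta$-sequence of pairwise disjoint intervals.

Fix $j<\omega$ with $x_1,x_\theta\in A_j$. The even ordinals in $[2,\theta)$ have order type $\theta$. Hence there is an even $\nu\in[2,\theta)$ with

$$A_j\cap[x_\nu,x_{\nu+2})=\emptyset. \tag{7}$$

Fix $L>j$ with $x_{\nu+1}\in A_{L-1}$.

Let $\iota\le\theta$. Apply the observation to the half-open intervals between consecutive points of $E\cap(x_\iota,x_{\iota+1})$. It yields $\delta\in E\cap(x_\iota,x_{\iota+1})$ such that $A_{L-1}\cap\delta$ is bounded below $\delta$. The sets $A_i$ increase with $i$, so

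$$p_\varepsilon(\xi)\restriction L=p_\varepsilon(\delta)\restriction L\quad\text{for all sufficiently large }\xi<\delta .$$

Choose such points $\delta_1,\delta_2,\delta_3,\delta_4$ for $\iota=0,\nu,\nu+1,\theta$, respectively. Then

$$e<\delta_1<x_1<\delta_2<x_{\nu+1}<\delta_3<x_\theta<\delta_4<\varepsilon .$$

Put $s_i=p_\varepsilon(\delta_i)\restriction L$. By (3), $s_1\le s_2\le s_3\le s_4$. By Lemma 4, $\Phi(s_1,s_3)$ and $\Phi(s_2,s_4)$ hold.

By (4), the points $x_1$, $x_\theta$ and $x_{\nu+1}$ witness, respectively, that

$$s_1(j)<s_2(j),\qquad s_3(j)<s_4(j),\qquad s_2(L-1)<s_3(L-1).$$

Since $[\delta_2,\delta_3)\subseteq[x_\nu,x_{\nu+2})$, equation (7) gives $s_2(i)=s_3(i)$ for all $i\le j$. Let $n$ be least with $s_2(n)\ne s_3(n)$. Then $j<n<L$, and (6) follows. ∎

### 3.3. Finding the edge

Take $n,L,s_1,\dots,s_4$ from Lemma 5. Put $\psi=\psi_{s_2,s_4}$ and $\psi'=\psi_{s_1,s_3}$. We choose ordinals $a<b<z<\alpha<\beta$ in this order. Each choice is from the intersection of an unbounded subset of $\kappa$ with a final segment of $\kappa$.

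1. By $\Phi(s_2,s_4)$, choose $a$ such that $\forall^*\xi\,\forall^*\eta\,\exists^*\alpha\ \psi(a,\xi,\eta,\alpha)$.
2. By $\Phi(s_1,s_3)$, choose $b>a$ such that $\forall^*\xi\,\forall^*\eta\,\exists^*\beta\ \psi'(b,\xi,\eta,\beta)$. Take $b$ so large that also $\forall^*\eta\,\exists^*\alpha\ \psi(a,b,\eta,\alpha)$.
3. Choose $z>b$ so large that both $\exists^*\alpha\ \psi(a,b,z,\alpha)$ and $\forall^*\eta\,\exists^*\beta\ \psi'(b,z,\eta,\beta)$.
4. Choose $\alpha>z$ such that $\psi(a,b,z,\alpha)$. Take $\alpha$ so large that also $\exists^*\beta\ \psi'(b,z,\alpha,\beta)$.
5. Choose $\beta>\alpha$ such that $\psi'(b,z,\alpha,\beta)$.

Then $(a,\alpha)$ and $(b,\beta)$ belong to $X$, and

$$p_\beta(z)\restriction L=s_1,\quad p_\alpha(b)\restriction L=s_2,\quad p_\beta(\alpha)\restriction L=s_3,\quad p_\alpha(z)\restriction L=s_4 .$$

Conditions (E1) and (E2) follow from (6).

To check (E3), let $b<\xi<\alpha$. If $\xi\le z$, then (3) gives

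$$p_\beta(\xi)\restriction L\le s_1\le s_2\le p_\alpha(\xi)\restriction L .$$

If $\xi\ge z$, then (3) gives

$$p_\beta(\xi)\restriction L\le s_3\le s_4\le p_\alpha(\xi)\restriction L .$$

In both cases, by (6), the middle inequality is strict at some coordinate below $n$. So (E3) holds.

Thus every set of type $\kappa^2$ contains an edge of $G_\kappa$. Together with Lemma 3, this proves Theorem A. ∎

## 4. Proof of Theorem B

Fix $k\ge1$. We prove the following statement by induction on $h\ge1$.

> $(*)_h$ Every ordinal $\rho<\kappa^{kh+1}$ carries a graph with no independent set of type $\kappa^{k+1}$ in which every clique has at most $2^{h-1}$ vertices.

For $h=1$, take the graph with no edges.

Assume $(*)_h$, and let $H$ be such a graph on $\sigma=\kappa^{kh}$. Every $\rho<\kappa^{k(h+1)+1}=\sigma\cdot\kappa^{k+1}$ is at most $\sigma\cdot\tau$ for some $\tau<\kappa^{k+1}$. So it suffices to construct a graph on $\tau\times\sigma$ for each such $\tau$.

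Fix injections $f:\tau\to\kappa$ and $g:\sigma\to\kappa$. Put a copy of $H$ on each set $\{a\}\times\sigma$. For $a\ne b$, join $(a,\alpha)$ and $(b,\beta)$ exactly when $(f(a),g(\alpha))$ and $(f(b),g(\beta))$ are adjacent in $G_\kappa$.

By Lemma 3, a clique has at most two nonempty columns. It therefore has at most $2^h$ vertices.

Let $X$ be independent. Its image under $f\times g$ is independent in $G_\kappa$. By Section 3 and Lemma 1(b), fewer than $\kappa$ columns of $X$ have size $\kappa$. Each of these columns is independent in $H$, so it has type $<\kappa^{k+1}$. The remaining columns together have type $<\kappa^{k+1}$ by Lemma 1(c). By Lemma 1(a), $X$ has type $<\kappa^{k+1}$. This proves $(*)_{h+1}$.

If $h=\lceil\log_2m\rceil$, then $2^{h-1}<m$. So $(*)_h$ gives $r(\kappa^{k+1},m)\ge\kappa^{kh+1}$. For $m=3$, the matching upper bound is (2) with $\ell=2$. ∎

## 5. Proof of Theorem C

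Assume PFA and fix $k\ge1$. By Theorem B, it suffices to prove

$$\omega_1^{kh+1}\to(\omega_1^{k+1},2^h)^2 \tag{8}$$

for all $h\ge1$. The case $h=1$ is trivial.

Assume (8) for $h$. Put $\sigma=\omega_1^{kh+1}$ and $m=2^h$. Let $W={}^k\omega_1\times\sigma$, ordered lexicographically, so that $W$ has type $\omega_1^{k(h+1)+1}$. Its *blocks* are the sets $B_t=\{t\}\times\sigma$. Let $G$ be a graph on $W$ with no clique of size $2m$. We must find an independent set of type $\omega_1^{k+1}$.

Call a subset of $W$ *thin* if it contains no clique of size $m$. Let $\mathcal J$ be the family of countable unions of thin sets.

If a thin set meets some block in type $\sigma$, then (8) gives the required independent set. So assume that this never happens. By Lemma 1(a), no block belongs to $\mathcal J$.

### 5.1. Generic vertices

Let $\mathcal M$ be the set of countable $N\prec H(\omega_2)$ with $W,G\in N$. Say that $v\in W$ is *generic over* $N\in\mathcal M$ if $v$ lies in no thin set that belongs to $N$.

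If $v$ is generic over $N$, then $v\notin N$, because singletons are thin. By elementarity, $v$ also lies in no member of $\mathcal J\cap N$. Since no block is in $\mathcal J$, every block contains a vertex generic over $N$.

Write $\Gamma(v)$ for the set of neighbours of $v$.

**Lemma 6.** *Let $v_1,\dots,v_d$ be generic over $N\in\mathcal M$. Let $S\in N$ be a subset of $W$ with $S\notin\mathcal J$. Then some $w\in S\cap N$ is adjacent to none of $v_1,\dots,v_d$.*

*Proof.* Each set $\Gamma(v_i)\cap N$ is thin. Otherwise it contains an $m$-clique $K$, and $K\in N$. The set of common neighbours of $K$ belongs to $N$ and contains $v_i$. That set is thin, since $G$ has no $2m$-clique. This contradicts the genericity of $v_i$.

Now suppose that $S\cap N\subseteq\bigcup_i\Gamma(v_i)$. Then every finite subset of $S$ that belongs to $N$ is a union of $d$ thin sets. By elementarity, the same holds for every finite subset of $S$. A set is thin exactly when its finite subsets are thin. So compactness of the product space $\{1,\dots,d\}^S$, as in [3], shows that $S$ is a union of $d$ thin sets. This contradicts $S\notin\mathcal J$. ∎

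### 5.2. The forcing

Let $\mathbb P$ consist of the pairs $p=(x_p,\mathcal N_p)$ such that:

1. $x_p$ is a finite independent subset of $W$;
2. $\mathcal N_p$ is a finite $\in$-chain of members of $\mathcal M$;
3. if $v\in x_p$ and $N\in\mathcal N_p$, then $v\in N$ or $v$ is generic over $N$;
4. for any two distinct vertices of $x_p$, some $N\in\mathcal N_p$ contains exactly one of them.

Put $q\le p$ if $x_q\supseteq x_p$ and $\mathcal N_q\supseteq\mathcal N_p$.

Fix a sufficiently large regular $\chi$. Call a countable $M\prec H(\chi)$ *suitable* if $W,G,\mathbb P,H(\omega_2)\in M$.

**Lemma 7.** *If $M$ is suitable and $N=M\cap H(\omega_2)$ belongs to $\mathcal N_q$, then $q$ is $(M,\mathbb P)$-generic. Consequently, $\mathbb P$ is proper.*

*Proof.* Let $D\in M$ be dense, and let $r\le q$ belong to $D$. We must find $r'\in D\cap M$ compatible with $r$.

By conditions 2 and 4, we can list $x_r\setminus N$ as $v_1,\dots,v_d$ and choose $N_i\in\mathcal N_r$ so that

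$$N\subseteq N_i,\qquad v_1,\dots,v_{i-1}\in N_i,\qquad v_i\notin N_i .$$

Let $T_d$ be the set of tuples $(w_1,\dots,w_d)$ for which some $r'\in D$ satisfies

$$x_{r'}=(x_r\cap N)\cup\{w_1,\dots,w_d\}\quad\text{and}\quad\mathcal N_{r'}\supseteq\mathcal N_r\cap N. \tag{9}$$

For $i=d,\dots,1$, let $T_{i-1}$ be the set of $(i-1)$-tuples $\bar w$ of vertices such that

$$\{w:\bar w^\frown w\in T_i\}\notin\mathcal J .$$

All the sets $T_i$ belong to $M\cap H(\omega_2)=N$.

We claim that $(v_1,\dots,v_i)\in T_i$ for every $i\le d$. For $i=d$, the condition $r$ is a witness. Suppose that the claim holds for some $i\ge1$. The set $\{w:(v_1,\dots,v_{i-1},w)\in T_i\}$ belongs to $N_i$ and contains $v_i$, which is generic over $N_i$. So this set is not in $\mathcal J$, and the claim holds for $i-1$.

In particular, the empty tuple belongs to $T_0$. Apply Lemma 6 repeatedly to choose $w_1,\dots,w_d\in N$ such that $(w_1,\dots,w_i)\in T_i$ for each $i$, and no $w_i$ is adjacent to any $v_j$. By elementarity, some $r'\in D\cap M$ satisfies (9) for this tuple. Note that $r'\in N$.

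We check that $(x_r\cup x_{r'},\mathcal N_r\cup\mathcal N_{r'})$ is a condition. Its vertex set is independent by (9) and the choice of the $w_i$. Every model in $\mathcal N_{r'}$ is both an element and a subset of $N$. Every model in $\mathcal N_r\setminus\mathcal N_{r'}$ includes $N$. Hence the models form an $\in$-chain.

Each $v_j$ is generic over $N$, and therefore over every model in $\mathcal N_{r'}$. Each vertex of $x_{r'}$ belongs to every model that includes $N$. This gives condition 3. Finally, $N$ separates $x_{r'}$ from the $v_j$, which gives condition 4. So $r$ and $r'$ are compatible.

For properness, let $p\in\mathbb P\cap M$. Then $(x_p,\mathcal N_p\cup\{N\})$ is a condition extending $p$, and we have just shown that it is $(M,\mathbb P)$-generic. ∎

### 5.3. The independent set

Choose suitable models $M_0\in M_1\in\dots\in M_k$. Put $t_i=M_{i-1}\cap\omega_1$ for $1\le i\le k$, and let $t=(t_1,\dots,t_k)$. Choose $v\in B_t$ generic over $M_k\cap H(\omega_2)$. Then

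$$q=\bigl(\{v\},\{M_i\cap H(\omega_2):i\le k\}\bigr)$$

is a condition. By Lemma 7, it is $(M_i,\mathbb P)$-generic for every $i\le k$.

Let $F\ni q$ be a generic filter, and work in $V[F]$. The set $X=\bigcup_{p\in F}x_p$ is independent. Define

$$Y_k=\{s\in{}^k\omega_1:X\cap B_s\text{ is uncountable}\},$$

and for $i=k,\dots,1$,

$$Y_{i-1}=\{s\in{}^{i-1}\omega_1:s^\frown\xi\in Y_i\text{ for uncountably many }\xi\}.$$

Each $M_i[F]$ is an elementary submodel of $H(\chi)^{V[F]}$ containing $X$ and all the sets $Y_j$. It has the same ground-model elements as $M_i$. Every countable set that belongs to it is also a subset of it.

The set $X\cap B_t$ belongs to $M_k[F]$ and contains $v\notin M_k[F]$. So it is uncountable, and $t\in Y_k$.

Suppose that $(t_1,\dots,t_i)\in Y_i$ with $i\ge1$. The set $\{\xi:(t_1,\dots,t_{i-1},\xi)\in Y_i\}$ belongs to $M_{i-1}[F]$ and contains $t_i\notin M_{i-1}[F]$. So it is uncountable, and $(t_1,\dots,t_{i-1})\in Y_{i-1}$.

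Hence the empty tuple belongs to $Y_0$. By downward induction on $i$, for each $s\in Y_i$ the part of $X$ in the blocks whose index extends $s$ has type at least $\omega_1^{k-i+1}$. Thus $X$ has type at least $\omega_1^{k+1}$.

Return to $V$. Since $\mathbb P$ preserves $\omega_1$, there is a name $\dot f$ that $q$ forces to be an increasing map from $\omega_1^{k+1}$ into $W$ with independent range. For each $\xi<\omega_1^{k+1}$, the conditions deciding $\dot f(\xi)$ are dense below $q$. There are $\aleph_1$ such dense sets, so PFA gives a filter below $q$ that meets all of them.

The values decided by this filter define an increasing map from $\omega_1^{k+1}$ into $W$ with independent range. This proves (8) for $h+1$, and Theorem C follows. ∎
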